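# Hypercontractive norms of Markov kernels can be approximated within $n^\varepsilon$ in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\varepsilon>0$, we give a deterministic polynomial-time algorithm that approximates the $2\to4$ norm of any Markov kernel on $n$ states within a factor $O(n^\varepsilon)$. The same holds for the $p\to q$ norm whenever $q$ and $p/(p-1)$ are integers at least $2$. It also holds for the spectral norm of any nonnegative tensor of fixed order. The previous polynomial-time guarantees for these problems lose a fixed power of $n$. The algorithm maximizes a conditional entropy on a tree whose sites are revealed in the order of a branching random walk. We prove that this concave relaxation converges to the logarithm of the norm, with error $O(\log n/\sqrt R)$ at depth $R$.

## 1. Introduction

Let $K$ be a Markov kernel between sets of size at most $n$, with input law $\mu$. For $p<q$, its hypercontractive norm is
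$$\|K\|_{p\to q}=\sup_{f\ne0}\frac{\|Kf\|_{L_q(\mu)}}{\|f\|_{L_p(\mu K)}} .$$
Write $p'=p/(p-1)$, and let $K^\star$ be the reverse kernel. Then $b=q'\log\|K^\star\|_{p\to q}$ is the least constant in the data-processing inequality
$$D_q(\nu K\|\mu K)\le \frac{q'}{p'}\,D_p(\nu\|\mu)+b\qquad\text{for all }\nu, \tag{1}$$
where $D_\alpha$ is Rényi divergence.

Esposito and Mondelli [1] seek computable bounds on contraction constants that apply to every kernel. Their main estimate bounds the norm of $K$ on mean-zero functions by a nested norm of its transition densities. It can be off by a power of $n$. For example, the noise operator with correlation $1/\sqrt3$ on $\{\pm1\}^m$ has $2\to4$ norm $1$ by Bonami's inequality. The nested norm is $((4/3)^m-1)^{1/2}\approx n^{0.21}$.

We ask whether every efficiently computable bound must lose a fixed power of $n$. The answer is no.

### Previous results

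**Matrices.** For nonnegative matrices and $p\ge q$, Bhaskara and Vijayaraghavan [2] compute the norm in polynomial time by analyzing Boyd's iteration. They leave $p<q$ open, even for nonnegative matrices, and relate it to Densest $k$-Subgraph.

For $p<q$, the best guarantees I know are those for general matrices. Guth, Maldague and Urschel [3] obtain $O(n^{(q-2)/(2q(q-1))})$ for $2\to q$, which is $O(n^{1/12})$ for $2\to4$. They obtain $O(n^{3-2\sqrt2})$ for all $p,q$. Hopkins and Tiegel [4] give other improved polynomial factors for $2\to q$. Additive approximations are also known [5, 6], but their error can greatly exceed the norm.

**Tensors.** Consider maximizing a degree-$k$ form with nonnegative coefficients over the unit sphere. Bhattiprolu, Ghosh, Guruswami, Lee and Tulsiani [7] obtain the factor $O_k((n/r)^{k/4-1/2})$ in time $n^{O(r)}$. They also prove polynomial gaps for degree-four sum-of-squares and for a spectral hierarchy.

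### New results

Fix $k\ge2$ and integers $d_1,\dots,d_k\ge2$. Put
$$c_i=1-1/d_i,\qquad p_i=1/c_i .$$
Let $A\ne0$ be a nonnegative tensor on $\mathcal Y_1\times\dots\times\mathcal Y_k$, where $|\mathcal Y_i|\le n$ and $n\ge2$. Using counting norms, define
$$\operatorname{val}(f_1,\dots,f_k)=\frac{\sum_yA(y)\prod_if_i(y_i)}{\prod_i\|f_i\|_{p_i}},\qquad \|A\|=\max_{f_i\ne0}\operatorname{val}(f_1,\dots,f_k).$$
This is the best constant in a discrete Brascamp–Lieb inequality. When every $d_i=2$, it is the spectral norm of $A$.

**Theorem 1.** *There is a deterministic algorithm that, given a rational $A$ and an integer $M\ge1$, outputs a number $B$ and nonnegative vectors $f_1,\dots,f_k$ with*
$$\operatorname{val}(f_1,\dots,f_k)\le\|A\|\le B\le 2^{k+5}\,n^{k/M}\operatorname{val}(f_1,\dots,f_k).$$
*Its running time is $n^{\exp(O(M^2))}$ times a polynomial in the input length. The implied constant depends only on $k$ and the $d_i$.*

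Taking $M=\lceil k/\varepsilon\rceil$ gives an $O(n^\varepsilon)$-approximation in polynomial time. Taking $M$ to be a small multiple of $\sqrt{\log n}$ gives a $2^{O(\sqrt{\log n})}$-approximation in time $\exp(n^\gamma)$, for any fixed $\gamma>0$.

**Corollary 2.** *For every fixed $\varepsilon>0$, the following can be done in deterministic polynomial time.*

**(a)** *Let $p'$ and $q$ be fixed integers at least $2$. Approximate $\|K\|_{p\to q}$ within $O(n^\varepsilon)$ for every $K$ and $\mu$, and find a function attaining the estimate. In particular, compute the least $b$ in (1) within $\varepsilon\log n+O(1)$.*

**(b)** *Maximize a form of fixed degree with nonnegative coefficients over the unit sphere of $\mathbb R^n$, within a factor $O(n^\varepsilon)$.*

**(c)** *Given the law $\mu$ of $X=(Y_1,\dots,Y_k)$, compute within $\varepsilon\log n+O(1)$ the least constants $b_1,b_2$ such that, for all $\nu$ and all $U$,*
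$$\sum_ic_iD(\nu_i\|\mu_i)\le D(\nu\|\mu)+b_1,\qquad \sum_ic_iI(U;Y_i)\le I(U;X)+b_2 .$$
*Here $\mu_i,\nu_i$ are marginals, and $U$ is any finite-valued variable jointly distributed with $X$.*

**(d)** *For any fixed $1<p\le2\le q<\infty$, approximate $\|K\|_{p\to q}$ within $O(n^{1/12+\varepsilon})$. For $p=2$, the factor is $O(n^{1/24+\varepsilon})$.*

**Scope.** The $n^\varepsilon$ guarantee needs the $d_i$ to be integers. The exponent of the running time is very large. The results do not give a multiplicative approximation to the Kullback–Leibler contraction coefficient.

The norm $\|K\|^0$ on mean-zero functions, used in [1], satisfies $\max\{1,\|K\|^0\}\le\|K\|_{p\to q}\le1+2\|K\|^0$. So (a) also approximates $\max\{1,\|K\|^0\}$, but it does not resolve values of $\|K\|^0$ below $1$.

### The idea and its sources

By duality, $\log\|A\|$ is the maximum of $H(X)-\sum_ic_iH(Y_i)$ plus a linear term. The negative entropies make this problem nonconcave.

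We arrange copies of $X$ on a tree in which each $Y_i$ is shared by $d_i$ copies, and we reveal the copies in a random order. By symmetry, a fraction $c_i=1-1/d_i$ of the information about $Y_i$ should reach the root from the other $d_i-1$ branches. The entropy left at the root when its turn comes should then be $H(X)-\sum_ic_iH(Y_i)$. That remaining entropy is concave in the joint law.

The difficulty is that truncating the tree breaks the symmetry, and the boundary of a tree is not negligible. Ordering by a branching random walk overcomes this (Lemma 7).

Several ingredients come from earlier work:

- The entropy duality is due to Carlen and Cordero-Erausquin [8].
- Matrix norms were linked to the Bethe functional on trees in [9].
- Entropy given a random past goes back to Kieffer [10]. It was studied on trees, with independent revealing times, in [11].
- Conditional-entropy relaxations appear in [12], and rounding by conditioning in [13].
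- Our choice of order is inspired by spatial coupling in coding theory [14].

The proofs below use only standard properties of entropy and polynomial-time linear programming.

## 2. The entropy formulation

Logarithms are in base $2$. Let $\mathcal X$ be the support of $A$. For $X=(Y_1,\dots,Y_k)$ with law $\nu$ on $\mathcal X$, put
$$\Phi(\nu)=H(X)-\sum_ic_iH(Y_i)+\mathrm E_\nu\log A(X).$$

**Lemma 3.** *We have $\log\|A\|=\max_\nu\Phi(\nu)$. For every $\nu$, the vectors $f_i=\nu_i^{c_i}$ satisfy $\log\operatorname{val}(f_1,\dots,f_k)\ge\Phi(\nu)$.*

*Proof.* It suffices to consider nonnegative unit vectors. These have the form $f_i=g_i^{c_i}$ with $g_i$ a probability vector. The Gibbs variational principle gives
$$\log\operatorname{val}(f_1,\dots,f_k)=\max_\nu\Big\{H(X)+\mathrm E_\nu\log A(X)+\sum_ic_i\mathrm E_\nu\log g_i(Y_i)\Big\}.$$
Now $\mathrm E_\nu\log g_i(Y_i)\le-H(Y_i)$, with equality when $g_i=\nu_i$. ∎

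## 3. The relaxation

### The tree

Consider the infinite bipartite tree of *sites* and *blocks* in which:

- each site is adjacent to one block of each type $i\in\{1,\dots,k\}$;
- each block of type $i$ is adjacent to $d_i$ sites.

Concretely, the sites are the elements of the free product $\mathbb Z_{d_1}*\dots*\mathbb Z_{d_k}$, with generators $\sigma_i$. The blocks of type $i$ are the cosets $v\langle\sigma_i\rangle$. The distance between two sites is the number of blocks on the path joining them.

Let the root $o$ be the identity, and let $\beta_i$ be its block of type $i$. Deleting $\beta_i$ splits the tree into $d_i$ *branches*. The *head* of a branch is its site adjacent to $\beta_i$. The branch headed by $o$ is the *inside* of $\beta_i$. The sites of the other branches form the *outside*, denoted $O_i$. The sets $O_1,\dots,O_k$ partition the sites other than $o$.

Let $D_r$ be the set of sites within distance $r$ of $o$. Let $E_{i,r}$ be the set of sites within distance $r$ of the head of their own branch at $\beta_i$. For $r\ge1$,
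$$E_{i,r-1}\subset D_r\subset E_{i,r},\qquad D_r\cap O_i=E_{i,r-1}\cap O_i . \tag{2}$$
The *rotation* $v\mapsto\sigma_iv$ is a tree automorphism. It preserves $E_{i,r}$ and permutes the branches at $\beta_i$ cyclically.

### Admissible laws

Fix $R\ge1$. A joint law $P$ of $\mathcal X$-valued variables $(X_v)_{v\in D_{R+1}}$ is *admissible* if, for each $i$:

- **(A1)** The $i$-th coordinates of the $X_v$ with $v$ adjacent to $\beta_i$ agree almost surely. Call their common value $Y_i$.
- **(A2)** The law of $(X_v)_{v\in E_{i,R}}$ is invariant under the rotation $v\mapsto\sigma_iv$.

These are linear constraints on $P$. We write $X_S=(X_v)_{v\in S}$.

### The order

Give each edge $(v,\beta)$ of the tree an independent label $\xi_{v\beta}$, uniform on $[0,1]$. Define times by $t_o=0$ and
$$t_v-t_u=\xi_{v\beta}-\xi_{u\beta}\qquad\text{whenever $u,v$ are adjacent to }\beta .$$
Almost surely all times are distinct. The labels are independent of the $X_v$. Entropies are always computed with the labels fixed, and $\mathbb E$ denotes the average over labels.

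For a set of sites $D$, put
$$Z^D(s)=(X_v: v\in D,\ t_v<s).$$
Define
$$h_r(P)=\mathbb E\,H\big(X_o\mid Z^{D_r}(0)\big),\qquad 
V_R=\max_{P\text{ admissible}}\big\{h_R(P)+\mathrm E_P\log A(X_o)\big\}.$$
Conditional entropy is concave in the joint law. Thus $V_R$ is the maximum of a concave function over a polytope. Also, $h_r(P)$ is nonincreasing in $r$.

**Theorem 4.** *Let $L=\sum_i\log|\mathcal Y_i|$ and $R=M(M+1)$. Then*
$$\log\|A\|\le V_R\le\log\|A\|+L/M .$$

We prove the two inequalities in Sections 4 and 5. Both use the following symmetry.

### Equal shares

Fix $i$. Let $u_0=o,u_1,\dots,u_{d_i-1}$ be the heads of the branches at $\beta_i$, and write $\xi_j=\xi_{u_j\beta_i}$. Define the *block clock* $\tau_v=t_v+\xi_0$. It orders the sites in the same way as $t$, and
$$t_v\le\tau_v\le t_v+1. \tag{3}$$
For $v$ in the branch headed by $u_j$,
$$\tau_v=\xi_j+a_v,\qquad a_v:=t_v-t_{u_j}, \tag{4}$$
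where $a_v$ depends only on labels within that branch. In particular, the law of $(\tau_v)$ is invariant under the rotation.

For $o\in D\subset D_{R+1}$ and $v\in D$, define the *credit*
$$\kappa_i^D(v)=I\big(Y_i;X_v\mid Z^D(t_v)\big)\ge0 .$$
Since $X_D$ determines $Y_i$, the chain rule gives
$$\sum_{v\in D,\ t_v\ge s}\kappa_i^D(v)=H\big(Y_i\mid Z^D(s)\big). \tag{5}$$

**Lemma 5.** *Let $P$ be admissible, let $E=E_{i,r}$ with $0\le r\le R$, and let $s\in[-\infty,\infty)$. Then*
$$\mathbb E\sum_{v\in E\setminus O_i,\ \tau_v\ge s}\kappa_i^E(v)=\frac1{d_i}\,\mathbb E\,H\big(Y_i\mid X_v: v\in E,\ \tau_v<s\big).$$

*Proof.* By (A1) and (A2), the rotation preserves the joint law of $Y_i$ and $X_E$. It also preserves the law of $(\tau_v)$. So all $d_i$ branches have the same expected total credit from sites with $\tau_v\ge s$. By (5), applied at time $s-\xi_0$, these totals sum to the expected conditional entropy on the right. ∎

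## 4. The relaxation is an upper bound

**Proposition 6.** *For every law $\nu$ of $X=(Y_1,\dots,Y_k)$ on $\mathcal X$, there is an admissible $P_\nu$ with $X_o\sim\nu$ and*
$$h_R(P_\nu)\ge H(X)-\sum_ic_iH(Y_i).$$

*Proof.* Draw $X_o\sim\nu$ and move outwards. On reaching a block of type $i$ from a site $u$, draw its other $d_i-1$ sites independently from $\nu$, conditioned to have the same $i$-th coordinate as $X_u$. Given $Y_i$, the branches at $\beta_i$ are independent and identically distributed. So the resulting law $P_\nu$ is admissible.

Write $D=D_R$. By the chain rule,
$$H(X_o)-h_R(P_\nu)=\sum_i\mathbb E\sum_{v\in D\cap O_i}I\big(X_o;X_v\mid Z^D(t_v)\big). \tag{6}$$
The terms with $t_v>0$ vanish, because $Z^D(t_v)$ then contains $X_o$.

Fix $i$ and $v\in D\cap O_i$, and write $E=E_{i,R-1}$. By (2), $Z^E(t_v)$ is a subfamily of $Z^D(t_v)$, and the two have the same outside part $Z_{\rm out}$. Given $Y_i$, the outside is independent of the inside. Therefore
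$$\begin{aligned}
I\big(X_o;X_v\mid Z^D(t_v)\big)
&=H\big(X_v\mid Z^D(t_v)\big)-H(X_v\mid Y_i,Z_{\rm out})\\
&\le H\big(X_v\mid Z^E(t_v)\big)-H(X_v\mid Y_i,Z_{\rm out})
=\kappa_i^E(v).
\end{aligned}$$
By (5) and Lemma 5 with $s=-\infty$, the expected sum of $\kappa_i^E(v)$ over $v\in E\cap O_i=D\cap O_i$ is $(1-1/d_i)H(Y_i)$. Substitute this into (6). ∎

With Lemma 3, this proves $V_R\ge\log\|A\|$.

## 5. The relaxation is nearly tight

Now let $P$ be any admissible law. No conditional independence is assumed.

Lemma 5 applies to the symmetric sets $E_{i,r}$, which depend on $i$. We need a version for the single set $D_r$. Individual credits are not monotone in the set of sites. However, the total inside credit is a difference of two bounded monotone functions.

For $T\ge0$ and $o\in D\subset D_{R+1}$, let
$$J_{i,T}(D)=\mathbb E\sum_{v\in D\setminus O_i,\ \tau_v\ge-T}\kappa_i^D(v),$$
where $\tau$ is the block clock at $\beta_i$. Put $\ell_i=\log|\mathcal Y_i|$.

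**Lemma 7.** *We can write $J_{i,T}(D)=F_{i,T}(D)-G_{i,T}(D)$, where $F_{i,T}$ and $G_{i,T}$ take values in $[0,(T+1)\ell_i]$ and are nonincreasing under inclusion.*

*Proof.* Fix all labels except $\xi_0$. By (4), this fixes $a_v$ for inside sites and $\tau_v$ for outside sites. For real $a,s$, let
$$g(a,s)=H(Y_i\mid X_{S(a,s)}),$$
where
$$S(a,s)=\{v\in D\setminus O_i: a_v<a\}\cup\{v\in D\cap O_i:\tau_v<s\}.$$
Let $g(a+,s)$ be defined in the same way with $a_v\le a$. Neither function depends on $\xi_0$.

The inside sites are ordered by the numbers $a_v$, which are almost surely distinct. So for an inside site $v$,
$$\kappa_i^D(v)=g(a_v,\tau_v)-g(a_v+,\tau_v).$$
The time $\tau_v=a_v+\xi_0$ is uniform on $[a_v,a_v+1]$. Averaging over $\xi_0$ gives
$$\mathbb E_{\xi_0}\big[\mathbf 1_{\{\tau_v\ge-T\}}\kappa_i^D(v)\big]
=\int_{-T}^\infty\mathbf 1_{\{s-1\le a_v<s\}}\big(g(a_v,s)-g(a_v+,s)\big)\,ds .$$

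Sum over the inside sites $v\in D$. For each fixed $s$, the sum of the integrands telescopes to $g(s-1,s)-g(s,s)$. When $s>1$, both terms vanish: since $a_o=0$, both conditioning sets contain $o$. Hence $J_{i,T}=F_{i,T}-G_{i,T}$ with
$$F_{i,T}(D)=\mathbb E\int_{-T}^1g(s-1,s)\,ds,\qquad G_{i,T}(D)=\mathbb E\int_{-T}^1g(s,s)\,ds .$$
Finally, $0\le g\le\ell_i$, and enlarging $D$ only adds conditioning. ∎

**Proposition 8.** *Let $R=M(M+1)$. For every admissible $P$, there is a set $S\subset D_R$ such that*
$$h_R(P)\le H(X_o\mid X_S)-\sum_ic_iH(Y_i\mid X_S)+L/M .$$

*Proof.* For $1\le r\le R$ and $T\ge0$, put
$$x(r,T)=\mathbb E\,H\big(X_o\mid Z^{D_r}(-T)\big),\qquad y_i(r,T)=\mathbb E\,H\big(Y_i\mid Z^{D_r}(-T)\big).$$

*Step 1: bound the inside credit.* By (2) and Lemma 7,
$$\begin{aligned}
J_{i,T}(D_r)&\le F_{i,T}(E_{i,r-1})-G_{i,T}(E_{i,r})\\
&=J_{i,T}(E_{i,r})+F_{i,T}(E_{i,r-1})-F_{i,T}(E_{i,r}).
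\end{aligned}$$
By (2) and (3), every $v\in D_r$ with $t_v<-T-1$ lies in $E_{i,r}$ and has $\tau_v<-T$. Lemma 5 therefore gives $J_{i,T}(E_{i,r})\le y_i(r,T+1)/d_i$. Thus
$$J_{i,T}(D_r)\le \frac{y_i(r,T)}{d_i}+e_i(r,T), \tag{7}$$
where
$$e_i(r,T)=\frac{y_i(r,T+1)-y_i(r,T)}{d_i}+\big[F_{i,T}(E_{i,r-1})-F_{i,T}(E_{i,r})\big].$$

*Step 2: bound the outside credit.* By (5), the sites of $D_r$ with $t_v\ge-T$ have expected total credit $y_i(r,T)$. By (3), the inside sites among them contribute at most $J_{i,T}(D_r)$. So (7) gives
$$\mathbb E\sum_{v\in D_r\cap O_i,\ t_v\ge-T}\kappa_i^{D_r}(v)\ge c_i\,y_i(r,T)-e_i(r,T). \tag{8}$$

*Step 3: apply the chain rule at the root.* The sets $O_i$ partition the sites other than $o$, so
$$x(r,T)-h_r(P)=\sum_i\mathbb E\sum_{v\in D_r\cap O_i,\ t_v\ge-T}I\big(X_o;X_v\mid Z^{D_r}(t_v)\big).$$
Since $Y_i$ is a function of $X_o$, each term is at least $\kappa_i^{D_r}(v)$. Using (8) and $h_R\le h_r$, we get
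$$h_R(P)\le x(r,T)-\sum_ic_i\,y_i(r,T)+\sum_ie_i(r,T). \tag{9}$$

*Step 4: average the errors.* Average over $r\in\{1,\dots,R\}$ and $T\in\{0,\dots,M-1\}$. The first part of $e_i$ telescopes in $T$, so its average is at most $\ell_i/(d_iM)\le\ell_i/(2M)$. The second part telescopes in $r$, so its average is at most
$$\frac1M\sum_{T=0}^{M-1}\frac{(T+1)\ell_i}R=\frac{(M+1)\ell_i}{2R}=\frac{\ell_i}{2M}.$$
Hence some pair $(r,T)$ has $\sum_ie_i(r,T)\le L/M$.

For that pair, $x(r,T)-\sum_ic_iy_i(r,T)$ is the average of $H(X_o\mid X_S)-\sum_ic_iH(Y_i\mid X_S)$ over the random set $S=\{v\in D_r:t_v<-T\}$. Choose an outcome $S$ that attains at least the average, and apply (9). ∎

For a value $z$ of $X_S$ with positive probability, let $\nu_{S,z}$ be the law of $X_o$ given $X_S=z$. Then
$$\sum_zP(X_S=z)\,\Phi(\nu_{S,z})=H(X_o\mid X_S)-\sum_ic_iH(Y_i\mid X_S)+\mathrm E_P\log A(X_o).$$
Proposition 8 therefore gives the rounding inequality
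$$\max_{S,z}\Phi(\nu_{S,z})\ge h_R(P)+\mathrm E_P\log A(X_o)-L/M. \tag{10}$$
By Lemma 3, the left side is at most $\log\|A\|$. This completes the proof of Theorem 4. ∎

## 6. The algorithm: proof of Theorem 1

Let $R=M(M+1)$, $W=|D_{R+1}|=\exp(O(M^2))$ and $N=|\mathcal X|\le n^k$. An admissible law has $N^W$ coordinates. We have
$$h_R(P)=\sum_{S\subset D_R}\lambda_S\,H(X_o\mid X_S),\qquad \lambda_S=\Pr\big[\{v\in D_R:t_v<0\}=S\big].$$
Each $\lambda_S$ is the volume of a polytope in dimension $O(W)$, defined by $O(W)$ inequalities with coefficients in $\{0,\pm1\}$. These rational numbers do not depend on $A$. They can be computed by triangulation in time $2^{\operatorname{poly}(W)}$.

**Linearization.** Let $\varphi(t)=-t\log t$ and $m=\lceil\log N\rceil$. Let $\tilde\varphi$ be the piecewise linear interpolant of $\varphi$ at the points $0,2^{-m},2^{-m+1},\dots,1$. It is concave, its pieces have rational coefficients, and
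$$0\le\varphi(t)-\tilde\varphi(t)\le t+2^{-m}. \tag{11}$$
Indeed, on $[2^{-j-1},2^{-j}]$ we have $jt\le\tilde\varphi(t)\le\varphi(t)\le(j+1)t$. On $[0,2^{-m}]$, the difference is $t\log(2^{-m}/t)\le2^{-m}$.

Replace $\varphi$ by $\tilde\varphi$ in
$$H(X_o\mid X_S)=\sum_{x,z}P(X_S=z)\,\varphi\!\left(\frac{P(X_o=x,X_S=z)}{P(X_S=z)}\right).$$
Each summand becomes a minimum of $m+1$ linear forms in $P$. By (11), the sum decreases by between $0$ and $1+N2^{-m}\le2$. Also replace $\log A$ by $\lfloor\log A\rfloor$.

The relaxation is now a rational linear program, which we solve exactly. Its optimal value $\tilde V$ and optimal solution $P$ satisfy
$$\log\|A\|-3\le V_R-3\le\tilde V\le h_R(P)+\mathrm E_P\log A(X_o).$$
Output $B=2^{\lceil\tilde V\rceil+3}$. Then $\|A\|\le B\le2^{\tilde V+4}$.

**Rounding.** Enumerate the at most $(N+1)^W$ pairs $(S,z)$. For each $\nu=\nu_{S,z}$, form the vectors $f_i=\nu_i^{c_i}$. Round their nonzero entries down to powers of $2$, which reduces $\operatorname{val}$ by a factor of at most $2^k$. Output a candidate whose value is within a factor $2$ of the best. By Lemma 3 and (10),
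$$\operatorname{val}(f_1,\dots,f_k)\ge2^{\tilde V-L/M-k-1}\ge2^{-k-5}\,n^{-k/M}B .$$
All steps take time $n^{\operatorname{poly}(W)}$ times a polynomial in the input length. ∎

## 7. Proof of Corollary 2

The norm is monotone and homogeneous in the entries of $A$. So irrational entries may be rounded within a factor $2$, at the cost of a factor $2$.

**(a)** Restrict to the supports of $\mu$ and $\mu K$. Take $d_1=q$ and $d_2=p'$, so that $p_1=q'$ and $p_2=p$. Set
$$A(x,y)=\mu(x)^{1/q}\,K(y\mid x)\,(\mu K)(y)^{-1/p}.$$
With $g=f_1\mu^{-1/q'}$ and $f=f_2(\mu K)^{-1/p}$,
$$\operatorname{val}(f_1,f_2)=\frac{\langle g,Kf\rangle_\mu}{\|g\|_{L_{q'}(\mu)}\|f\|_{L_p(\mu K)}} .$$
By duality, $\|A\|=\|K\|_{p\to q}$. By Hölder's inequality, $\|Kf\|_q/\|f\|_p\ge\operatorname{val}(f_1,f_2)$. Apply Theorem 1. For (1), apply this to the kernel $K^\star$ with input law $\mu K$.

**(b)** Write the form as $Q(x)=A(x,\dots,x)$ with $A$ symmetric and nonnegative, and take every $d_i=2$. The maximum of $Q$ on the sphere is at most $\|A\|$. Normalize the vectors from Theorem 1 to unit length, and let $x=\sum_if_i$. Then $\|x\|_2\le k$, and nonnegativity gives $Q(x)\ge k!\operatorname{val}(f_1,\dots,f_k)$. Hence $Q(x/\|x\|_2)\ge e^{-k}\operatorname{val}(f_1,\dots,f_k)$.

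**(c)** For $b_1$, take $A(y)=\mu(y)\prod_i\mu_i(y_i)^{-c_i}$ on the support of $\mu$. Then $\Phi(\nu)=\sum_ic_iD(\nu_i\|\mu_i)-D(\nu\|\mu)$, so $b_1=\log\|A\|$.

For $b_2$, note that $b_2=\Gamma+\sum_ic_iH(Y_i)-H(X)$, where
$$\Gamma=\sup_U\Big\{H(X\mid U)-\sum_ic_iH(Y_i\mid U)\Big\}.$$
Maximize $h_R(P)$ over admissible laws with the additional linear constraint $X_o\sim\mu$. By Proposition 8 with $U=X_S$, the maximum is at most $\Gamma+L/M$.

Conversely, given $U$, mix the laws $P_\nu$ of Proposition 6 over the conditional laws $\nu$ of $X$ given $U$. The mixture is admissible and has root marginal $\mu$. Concavity of $h_R$ shows that the maximum is at least $\Gamma$. Linearize as in Section 6.

**(d)** Allow real $d_i\ge2$, and let $j_i=\lfloor d_i\rfloor$. Write $\Phi_c$ to show the dependence on $c=(c_i)$. Lemma 3 holds for real exponents. Choose random $\hat c_i\in\{1-1/j_i,\ 1-1/(j_i+1)\}$ with mean $c_i$. Then
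$$\mathrm E(c_i-\hat c_i)_+\le\frac1{4j_i(j_i+1)}\le\frac1{24},$$
and this expectation is zero if $d_i$ is an integer.

Run the algorithm for each possible $\hat c$. Its list of candidates contains a law $\nu_{\hat c}$ that maximizes $\Phi_{\hat c}$ within $L/M+3$. Since $\Phi_c$ is affine in $c$,
$$\max\Phi_c\le\mathrm E\max\Phi_{\hat c},\qquad 
\Phi_c(\nu_{\hat c})\ge\Phi_{\hat c}(\nu_{\hat c})-\sum_i(c_i-\hat c_i)_+\log n .$$
Averaging shows that some candidate maximizes $\Phi_c$ within $L/M+3$, plus $\frac1{24}\log n$ for each noninteger $d_i$. Apply Lemma 3 to the matrix in (a). ∎

## 8. Open questions

Integrality enters through the $d_i$ symmetric branches in Lemma 5. Does the $n^\varepsilon$ guarantee hold for all real weights $c_i$? Small weights are the case relevant to Kullback–Leibler contraction curves and the information bottleneck.

Can the running time be reduced to $n^{\operatorname{poly}(M)}$? That would give constant-factor approximations in quasi-polynomial time.
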